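# Degenerate wave equations on graded groups: the critical Gevrey index and space-dependent speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruzhansky and Taranto studied $u_{tt}+a(t)\mathcal Ru=0$ for Rockland operators $\mathcal R$. For $0\le a\in C^\alpha$ we prove well-posedness on every time interval up to and including the critical Gevrey index $s=1+\alpha/2$. For sub-Laplacians, and for arbitrary systems of vector fields, we obtain the same sharp range for every $\alpha>0$ when the speed $a(t,x)\ge0$ also depends on space. If the speed is analytic or of finite type in time, we obtain $C^\infty$ well-posedness in every dimension.

## 1. Results

Fix $T>0$. For $\alpha>0$ put
$$m=\lceil\alpha\rceil-1,\qquad \Lambda^\alpha=C^{m,\alpha-m}([0,T]),\qquad s_\alpha=1+\alpha/2 .$$
Thus $C^l\subset\Lambda^l$ for integers $l$. Let $G^s$ be the ordinary local Gevrey class on $\mathbb R^n$. For a positive Rockland operator $\mathcal R$ on a graded group $\mathbb G$, let $\mathcal G^s_{\mathcal R}$ consist of the $f$ with $e^{B\mathcal R^{1/(2s)}}f\in L^2(\mathbb G)$ for some $B>0$.

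### 1.1 What was known

**Speeds $a(t)$.** Theorem 1.1 of Ruzhansky and Taranto [RT] concerns
$$u_{tt}+a(t)\mathcal Ru=0,\qquad u(0)=u_0,\quad u_t(0)=u_1. \tag{1}$$
It transfers to graded groups the results of Colombini–De Giorgi–Spagnolo [CDS] and Colombini–Jannelli–Spagnolo [CJS].

* For $a>0$ (Cases 1 and 2), the problem is well posed in Sobolev spaces if $a$ is Lipschitz, and in $\mathcal G^s_{\mathcal R}$ for $s<1/(1-\alpha)$ if $a\in\Lambda^\alpha$ with $\alpha<1$. Ghisi and Gobbino [GG] showed, for abstract wave equations, that global well-posedness fails at $s=1/(1-\alpha)$.
* For $0\le a\in C^\alpha$ (Cases 3 and 4), the range is $s<s_\alpha$. The estimate of [CJS] gives growth $\exp(C\lambda^{1/s_\alpha})$ at frequency $\lambda$, which does not give global well-posedness at $s=s_\alpha$.

Case 4 is printed in [RT] with the range $s<1+\alpha$. Its proof replaces $\alpha$ by $2\alpha$ and yields $s<1+\alpha/2$. The printed range is false; see §7.

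**General speeds $a(t,x)\ge0$, Gevrey data.** Nishitani [N2] obtained $s<s_\alpha$ for $\alpha\le2$; see also [DA]. Beyond $s=2$, the best results I know are in one space dimension:

* $s<5/2$ for sufficiently regular $a$ (Nishitani [N3]);
* larger ranges for sums of powers (Colombini–Nishitani [CN1]);
* $s<s_\alpha$ for products $a_1(t)a_2(x)$ (Colombini–Nishitani [CN2]).

**Smooth data.** Oleinik [O] proved $C^\infty$ well-posedness under a one-sided differential inequality in $t$. Without such an inequality, in one space dimension, it holds for analytic $a(t,x)$ [N1]. It also holds there for $a$ of finite type in $t$, under an additional assumption on its discriminant [CNOP]. It can fail for smooth $a(t)\ge0$ [CS], and for general analytic nonnegative coefficient matrices in dimension $n\geq 2$ [D].

### 1.2 What is new

The first theorem closes the range in the degenerate cases of [RT].

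**Theorem 1.** Let $\mathcal R$ be any positive Rockland operator, let $0\le a\in\Lambda^\alpha$, and let $1\le s\le 1+\alpha/2$. For $u_0,u_1\in\mathcal G^s_{\mathcal R}$, problem (1) has a unique solution in $C^2([0,T];\mathcal G^s_{\mathcal R})$. For all $0<B'<B$,
$$\sup_{t}\sum_{j=0}^2\|e^{B'\mathcal R^{1/(2s)}}\partial_t^ju(t)\|_{L^2}\le C_{B,B'}\sum_{j=0}^1\|e^{B\mathcal R^{1/(2s)}}u_j\|_{L^2}.$$

The principal results allow the speed to depend on $x$. They concern second order operators. Let $X=(X_1,\dots,X_q)$ be real, time-independent vector fields on $\mathbb R^n$, and consider
$$Pu:=u_{tt}-\sum_{j,k}M_{jk}(t,x)X_jX_ku+\sum_jg_j(t,x)X_ju+c(t,x)u=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1). \tag{2}$$
The coefficients are real and $M$ is symmetric. Put $a=q^{-1}\operatorname{tr}M$, and write $M[\xi]=M\xi\cdot\xi$. We assume:

**(H1)** $a\ge0$, and on each compact set $M\ge\kappa a\,\mathrm{Id}$ and $|g|\le C\sqrt a$ for some $\kappa,C>0$.

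**(H2)** There is a smooth proper function $\rho:\mathbb R^n\to[0,\infty)$ with $M[X\rho]$ bounded.

**Theorem 2.** Let $s>1$ and $\alpha>0$, and assume (H1) and (H2). Let the $X_j$ have $G^s$ coefficients, let $M,g,c\in C([0,T];G^s)$, and let $x\mapsto M(\cdot,x)$ be continuous into $\Lambda^\alpha$. Suppose that either

* (a) $s\le1+\alpha/2$; or
* (b) $a>0$, $\alpha\le1$ and $s(1-\alpha)<1$.

Then for all $u_0,u_1\in G^s$, problem (2) has a solution in $C^2([0,T];G^s)$. It is unique in $C^2([0,T]\times\mathbb R^n)$.

**Theorem 3.** Assume (H1) and (H2), with $M=a\,\mathrm{Id}$ and all coefficients smooth. Suppose that on each compact set, for some $d$ and $C$,
$$|\partial_t^{d+1}a|\le C\sum_{j=0}^d|\partial_t^ja|. \tag{3}$$
Then (2) has a unique solution in $C^\infty([0,T]\times\mathbb R^n)$ for all smooth data.

By compactness, (3) holds if at every point some $\partial_t^ja$, $j\ge0$, is nonzero. It also holds if $a$ is real analytic near $[0,T]\times\mathbb R^n$. Indeed, the ring of analytic germs is Noetherian, so near each point $\partial_t^{d+1}a=\sum_{j\le d}b_j\partial_t^ja$ for some $d$. Differentiating gives such a relation for every larger $d$, and compactness applies again.

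**Examples and comparison.** Let $\mathcal L=-\sum X_j^2$ be a sub-Laplacian on a stratified group, in exponential coordinates. Then
$$u_{tt}+a(t,x)\mathcal Lu=0$$
satisfies (H1) and (H2) for every bounded $a\ge0$. For $\rho$, take a smooth homogeneous quasi-norm, modified near the origin.

For $a=a(t)$ on a group of step $r$, [RT, Corollary 1.2] takes $G^s$ data to $G^{sr}$ solutions. Theorem 2 shows that, for sub-Laplacians, this loss of Gevrey regularity does not occur. Part (b) has the classical index and is included to cover all four cases of [RT].

To my knowledge, Theorems 2(a) and 3 are new already for $u_{tt}=a(t,x)\Delta u$ and $u_{tt}=\operatorname{div}(a(t,x)\nabla u)$. Theorem 2(a) extends the full range of [CJS], with its endpoint, to general $a(t,x)$. In particular, smoothness in time gives every $s>1$, in place of $s<5/2$. Theorem 3 extends the results of [N1] and [CNOP] for these equations to all dimensions, and removes the discriminant assumption. The index $1+\alpha/2$ is sharp (§7).

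### 1.3 Method

We use the approximate energies of [CDS, CJS], Glaeser's inequality, and Oleinik's commutator inequality [O]. The natural weight $\int_0^t|a_t|/(a+\varepsilon^2)\,dt$, taken at fixed $x$, is too irregular in $x$, as noted in [CN2]. We instead maximise this integral over all curves of speed $O(\sqrt{a+\varepsilon^2})$. The key estimate (§3) shows that the maximum obeys the same bound as when $a$ is independent of $x$. The resulting weight is only Lipschitz, so we recover regularity by an iteration in physical space (§6).

## 2. Reductions

Glaeser's inequality states that $|\nabla f|^2\le2\|\nabla^2f\|_\infty f$ for $0\le f\in C^2(\mathbb R^n)$. Applied to $M[\xi]$ times a cutoff, it gives $|\nabla_xM|\le C\sqrt a$ on compact sets.

Write $Xu=\sigma(x)\nabla u$ and $A=\sigma^TM\sigma$. Replacing $g_k$ by $g_k+\sum_j(X_jM_{jk}+M_{jk}\operatorname{div}X_j)$ preserves (H1) and puts $P$ in the form
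$$Pu=u_{tt}-\operatorname{div}(A\nabla u)+g\cdot\sigma\nabla u+cu. \tag{4}$$
This form shows that the hypotheses are preserved by taking the formal adjoint and by reversing time.

Normalise $\rho$ so that $A[\nabla\rho]\le1/2$. For Theorems 2 and 3 it suffices to prove the following.

> $(*)$ For real data supported in $\{\rho_1\le\rho\le\rho_2\}$ there is a solution of the asserted regularity supported in $\{\rho_1-t\le\rho\le\rho_2+t\}$.

Indeed, decompose general data by a locally finite partition of unity of class $G^s$ or $C^\infty$. By $(*)$, the sum of the corresponding solutions is locally finite.

For uniqueness, let $u\in C^2$ solve (2) with zero data. By $(*)$, solve $P^*v=0$ backwards from $t_1$ with $v(t_1)=0$ and $v_t(t_1)=\psi$, where $\psi$ is a test function of the relevant class. Then $\int(u_tv-uv_t)\,dx$ is constant, so $\int u(t_1)\psi=0$. Hence $u=0$.

To prove $(*)$ we may alter $P$ outside $\Omega=\{\rho\le\rho_2+T+1\}$. Take nonnegative cutoffs of the relevant class, with $\chi=1$ near $\Omega$ and $\tilde\chi=1$ on $\operatorname{supp}\chi$. In (4), replace $\sigma,c,M,g$ by $\chi\sigma,\chi c,\tilde\chi^2M,\tilde\chi g$. This preserves (H1) and (3).

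**In §§3–6 these coefficients therefore have compact support in $x$.** In particular,
$$\big|\sqrt{a(t,x)}-\sqrt{a(t,y)}\big|\le C|x-y|,\qquad |M|\le Ca,\qquad |g\cdot\sigma\xi|^2\le CA[\xi]. \tag{5}$$
In case (b), $a$ has a positive lower bound on $[0,T]\times\operatorname{supp}\sigma$.

## 3. Variation of the speed along causal curves

For Theorem 3, set $\alpha=2$. For $0<h\le1$ define
$$M_h=M+h^\alpha\,\mathrm{Id}\quad(\alpha>1),\qquad M_h=\frac1h\int_t^{t+h}M(\tau,x)\,d\tau+h^\alpha\,\mathrm{Id}\quad(\alpha\le1),$$
where $M(\tau,x)=M(T,x)$ for $\tau>T$. Then $M_h\ge h^\alpha\mathrm{Id}$ and $|M_h-M|\le Ch^\alpha$. Together with (H1), these give
$$C^{-1}(a+h^\alpha)\,\mathrm{Id}\le M_h\le C(a+h^\alpha)\,\mathrm{Id}. \tag{6}$$

Fix $K>0$. For $\mu\ge0$, call a Lipschitz curve $\gamma:[0,T]\to\mathbb R^n$ **$\mu$-causal** if
$$|\dot\gamma(t)|\le K\sqrt{a(t,\gamma(t))+\mu}\quad\text{a.e.}$$
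Put
$$Q_h=\frac{|\partial_tM_h|}{a+h^\alpha},\qquad \mathcal Q(h)=\sup_{\gamma\ h^\alpha\text{-causal}}\int_0^TQ_h(t,\gamma(t))\,dt .$$
Throughout, $\partial_t$ is the partial derivative at fixed $x$.

**Proposition 4.**

1. If $x\mapsto M(\cdot,x)$ is continuous into $\Lambda^\alpha$, then $\mathcal Q(h)=o(1/h)$ as $h\to0$.
2. Under the assumptions of Theorem 3, $\mathcal Q(h)\le C\log(2/h)$.

### 3.1 Preliminaries

For a $\mu$-causal curve write
$$r(t)=\sqrt{a(t,\gamma(t))},\qquad Z=\{t:r(t)^2\le\mu\}.$$
Intervals are closed subintervals of $[0,T]$. By (5) and causality, for every interval $J$,
$$\big|\sqrt{a(t,x)}-r(t)\big|\le C|J|\big(\max_Jr+\sqrt\mu\big)\qquad(t\in J,\ x\in\gamma(J)). \tag{7}$$

For the rest of this subsection let $\alpha>1$. Define
$$V(\mu)=\sup_{\gamma\ \mu\text{-causal}}\int_Z|\partial_tM(t,\gamma(t))|\,dt.$$
A $\mu$-causal curve is $\mu'$-causal for every $\mu'\ge\mu$. Splitting dyadically according to the size of $r^2$ therefore gives
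$$\mathcal Q(h)\le C+2\sum_{j\ge0,\ 2^jh^\alpha\le1}\frac{V(2^jh^\alpha)}{2^jh^\alpha}. \tag{8}$$

For a matrix function $f$ on an interval $I$, define the seminorm
$$\operatorname{err}_I(f)=\inf_{\deg p\le m}\big(\|f-p\|_{L^\infty(I)}+|I|\,\|f'-p'\|_{L^\infty(I)}\big).$$
It is monotone in $I$. Taylor's formula and Markov's inequality for polynomials give
$$\operatorname{err}_I(f)\le C|I|^\alpha\|f\|_{\Lambda^\alpha},\qquad |I|\,\|f'\|_{L^\infty(I)}\le C\big(\|f\|_{L^\infty(I)}+\operatorname{err}_I(f)\big). \tag{9}$$

### 3.2 Two lemmas

**Lemma 5.** Let $\alpha>1$, $0<\ell\le1$ and $\mu=\ell^\alpha$, and let $\gamma$ be $\mu$-causal. Suppose that $|I|\le\sqrt\ell$ and that $\operatorname{err}_I(M(\cdot,x))\le H\mu$ for all $x\in\gamma(I)$. Then
$$\int_{Z\cap I}|\partial_tM(t,\gamma(t))|\,dt\le C_H\,\mu,$$
with $C_H$ independent of $\ell$, $I$ and $\gamma$.

*Proof.* Put $S_k=\ell^{k/2}+\sqrt\mu$. We show by induction that $Z\cap I$ is covered by at most $(m+1)^k$ intervals $J\subset I$ on which $r\le C_kS_k$. For $k=0$ this holds because $a$ is bounded.

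Let $J$ be an interval of generation $k$, and fix $x\in\gamma(J)$. By (7),
$$\big|\sqrt{a(\cdot,x)}-r\big|\le C\sqrt\ell\,S_k\le CS_{k+1}\quad\text{on }J.$$
Choose a real polynomial $p$ of degree at most $m$ with $|a(\cdot,x)-p|\le C\mu$ on $I$. Then $p\le C'S_{k+1}^2$ on $Z\cap J$. The set $\{t\in J:p(t)\le C'S_{k+1}^2\}$ has at most $m+1$ components. On each of them the same two inequalities give $r\le C_{k+1}S_{k+1}$. This completes the induction.

Take $k=\lceil\alpha\rceil$, so that $S_k\le2\sqrt\mu$. On each resulting interval $J$ we have $r\le C\sqrt\mu$. By (7) and (5), $|M|\le C\mu$ on $J\times\gamma(J)$. By (9), $|J|\,|\partial_tM|\le C\mu$ there. Integrate over $J$ and sum. ∎

The next lemma is what yields the endpoint.

**Lemma 6.** Let $\alpha>0$ and let $\gamma$ be $0$-causal. Let $t_0\in(0,T)$ be a Lebesgue density point of $Z=\{r=0\}$. Put $x_0=\gamma(t_0)$ and $I=[t_0-\ell,t_0+\ell]$. Then, as $\ell\to0$,
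$$\|M(\cdot,x_0)\|_{L^\infty(I)}=o(\ell^\alpha).$$
If $\alpha>1$, then also $\operatorname{err}_I(M(\cdot,x_0))=o(\ell^\alpha)$.

*Proof.* Let $S^2=\max_Ia(\cdot,x_0)$. For small $\ell$, (7) gives first $\max_Ir\le2S$, and then $a(\cdot,x_0)\le C\ell^2S^2$ on $Z\cap I$.

Fix $\delta\in(0,1)$. For small $\ell$, every interval $J\subset I$ of length $\delta\ell$ satisfies $|J\cap Z|\ge|J|/2$. It therefore contains $m+1$ points of $Z$ at mutual distances at least $|J|/(4m+4)$. Apply Lagrange interpolation at these points to a Taylor polynomial of $a(\cdot,x_0)$ on $J$. This gives
$$\max_Ja(\cdot,x_0)\le C\ell^2S^2+C(\delta\ell)^\alpha,$$
with $C$ independent of $\delta$. These intervals cover $I$, so $S^2\le C(\delta\ell)^\alpha$ for small $\ell$.

If $\alpha>1$, then (9) on each $J$ gives $|\partial_tM(\cdot,x_0)|\le C(\delta\ell)^{\alpha-1}$ on $I$. Since $\delta$ is arbitrary, both claims follow. ∎

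### 3.3 Proof of Proposition 4(1)

Let $\ell_k\to0$ and $\mu_k=\ell_k^\alpha$, and let $\gamma_k$ be $\mu_k$-causal. Curves that miss the spatial support of $M$ contribute nothing. The others are uniformly bounded and uniformly Lipschitz. Passing to subsequences, it suffices to treat the case where $\gamma_k\to\gamma$ uniformly. The limit $\gamma$ is $0$-causal.

Almost every $t\in(0,T)$ is of one of two kinds:

* (I) $a(t,\gamma(t))>0$;
* (II) $t$ is a density point of $\{\tau:a(\tau,\gamma(\tau))=0\}$.

**The case $\alpha\le1$.** The functions
$$\ell_kQ_{\ell_k}(t,\gamma_k(t))=\frac{|M(t+\ell_k,\gamma_k(t))-M(t,\gamma_k(t))|}{a(t,\gamma_k(t))+\ell_k^\alpha}$$
are uniformly bounded. They tend to $0$ at points of kind (I). At points of kind (II), Lemma 6 bounds the numerator by
$$o(\ell_k^\alpha)+\ell_k^\alpha\|M(\cdot,\gamma_k(t))-M(\cdot,\gamma(t))\|_{\Lambda^\alpha}=o(\ell_k^\alpha).$$
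Dominated convergence gives the result.

**The case $\alpha>1$.** Cut $[0,T]$ into $O(1/\ell)$ intervals of length at most $\ell=\mu^{1/\alpha}$. Lemma 5 and (9) show that $\omega(\mu)=\mu^{1/\alpha-1}V(\mu)$ is bounded on $(0,1]$. By (8),
$$h\mathcal Q(h)\le Ch+2\sum_{j\ge0,\ 2^jh^\alpha\le1}2^{-j/\alpha}\omega(2^jh^\alpha).$$
It remains to show that $\omega(\mu)\to0$. Equivalently, we show that $\int_0^Tf_k\to0$, where
$$f_k(t)=\frac{\ell_k}{\mu_k}\,|\partial_tM(t,\gamma_k(t))|\,\mathbf 1_{\{a(t,\gamma_k(t))\le\mu_k\}}.$$

Fix an integer $B\ge1$ and put
$$I_k(t)=[t-B\ell_k,t+B\ell_k]\cap[0,T],\qquad \psi_k(t)=\frac1{B\ell_k}\int_{I_k(t)}f_k.$$
For large $k$, Fubini's theorem gives $\int_0^T f_k\le\int_0^T\psi_k$. Cutting $I_k(t)$ into $2B$ equal pieces and using Lemma 5 gives $\psi_k\le C$.

At a point of kind (I), $\psi_k(t)=0$ for large $k$. At a point of kind (II), Lemma 6 and (9) give, uniformly for $x\in\gamma_k(I_k(t))$,
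$$\operatorname{err}_{I_k(t)}(M(\cdot,x))\le o(\mu_k)+CB^\alpha\mu_k\|M(\cdot,x)-M(\cdot,\gamma(t))\|_{\Lambda^\alpha}=o(\mu_k).$$
For large $k$ we also have $|I_k(t)|\le\sqrt{\ell_k}$. Lemma 5 then applies to the whole of $I_k(t)$ with $H=1$. It gives $\psi_k(t)\le C/B$, with $C$ independent of $B$ and $t$.

By the reverse Fatou lemma, $\limsup\int f_k\le CT/B$. Let $B\to\infty$. ∎

### 3.4 Proof of Proposition 4(2)

By (8), it suffices to show that $V(\mu)\le C\mu$.

For an interval $J$ with $0<|J|\le1$ and any $x$, the function $f(\tau)=a(\min J+|J|\tau,x)$ satisfies (3) on $[0,1]$ with the same constant. Hence
$$\|f\|_{C^{d+1}}\le C\min_\tau\max_{j\le d}|f^{(j)}(\tau)|,\qquad \|f\|_{C^{d+1}}\le C\|f\|_\infty. \tag{10}$$
The first bound is Gronwall's inequality for $(f,\dots,f^{(d)})$. The second follows from (3) and the interpolation inequality $\|f\|_{C^d}\le\delta\|f^{(d+1)}\|_\infty+C_\delta\|f\|_\infty$.

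Let $\gamma$ be $\mu$-causal. We will choose a large $C_1$ and a small $\ell_0$, independent of $\mu$ and $\gamma$. Call $J$ *good* if $a\le C_1\mu$ on $J\times\gamma(J)$. By (10), a good interval contributes at most $C\mu$ to $\int|\partial_ta(t,\gamma(t))|\,dt$. So it suffices to cover $Z$, up to finitely many points, by boundedly many good intervals.

For $1\le k\le d$, say that $J$ has *type $k$* if
$$\max_J|\partial_t^ka(\cdot,x)|\le3\min_J|\partial_t^ka(\cdot,x)|\qquad\text{for every }x\in\gamma(J).$$
Declare every interval to have type $d+1$. Types pass to subintervals.

**Claim.** Suppose $J$ has type $k$, has length in $(0,\ell_0]$, has both endpoints in $Z$, and is not good. Then $Z\cap J$ is covered by boundedly many subintervals with types in $\{1,\dots,k-1\}$. In particular, $k\ne1$.

To prove this, let $S^2>C_1\mu$ be the maximum of $a$ on $J\times\gamma(J)$, attained with $x=x_0$. For $x\in\gamma(J)$ put
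$$f_x(\tau)=S^{-2}a(\min J+|J|\tau,x),\qquad f=f_{x_0}.$$
Then $0\le f_x\le1$, $\max f=1$ and $\|f_x\|_{C^{d+1}}\le C$.

Causality gives $\operatorname{diam}\gamma(J)\le C\ell_0S$, so (5) gives $\|f_x-f\|_\infty\le C\ell_0$. At the points $\tau$ corresponding to $Z$, including $0$ and $1$, it follows that $f\le C_1^{-1}+C\ell_0$. Given $\zeta>0$, interpolation therefore lets us choose $\ell_0$ and $C_1$ so that
$$\|f_x-f\|_{C^d}\le\zeta,\qquad f\le\zeta\ \text{ at the points corresponding to }Z. \tag{11}$$

Put $W(\tau)=\max_{j<k}|f^{(j)}(\tau)|$. We show that $W\ge c_0>0$ for small $\zeta$, with $c_0$ independent of $\zeta$. For $k=d+1$ this is (10). For $k\le d$, let $\Theta=\max|f^{(k)}|$. Taylor expansion from $\tau$, first to the farther endpoint and then to a maximum point of $f$, gives
$$\frac{\Theta}{3\cdot2^kk!}\le\zeta+3W(\tau),\qquad 1\le3W(\tau)+\Theta .$$
Thus $1\le C(\zeta+W(\tau))$, as required. Fix such a $\zeta$ with $\zeta\le c_0/4$.

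Cut $[0,1]$ into boundedly many pieces on which every $f^{(j)}$, $j\le d$, oscillates by at most $c_0/4$. Suppose a piece contains a point $\tau$ corresponding to $Z$. Then $y=|f^{(j)}(\tau)|\ge c_0$ for some $j<k$, and $j\ne0$ by (11). On this piece $y/2\le|f_x^{(j)}|\le3y/2$ for all $x\in\gamma(J)$. The corresponding subinterval of $J$ has type $j$. This proves the claim.

Now cut $[0,T]$ into $\lceil T/\ell_0\rceil$ equal intervals. Replace each by the convex hull of its intersection with $Z$, and discard empty sets and single points. Keep the good intervals, apply the claim to the others, and repeat. The type decreases in every round. After at most $d+1$ rounds we have the required cover. ∎

## 4. The weights

The following is the standard value-function construction of optimal control.

**Lemma 7.** Let $b>0$ be bounded and continuous on $[0,T]\times\mathbb R^n$, and uniformly Lipschitz in $x$. Let $Q\ge0$ be bounded and uniformly continuous. There is a Lipschitz function $\phi$ such that
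$$\partial_t\phi\ge b|\nabla\phi|+Q\ \text{ a.e.},\qquad 0\le\phi\le T+\sup_{|\dot\gamma|\le b(t,\gamma)}\int_0^TQ(t,\gamma(t))\,dt.$$

*Proof.* Choose a Lipschitz function $\tilde Q$ with $Q\le\tilde Q\le Q+1$. For a measurable control $z:[0,T]\to\{|z|\le1\}$, let $\gamma_{t,x,z}$ solve $\dot\gamma=b(\tau,\gamma)z(\tau)$ with $\gamma(t)=x$. Set
$$\phi(t,x)=\sup_z\int_0^t\tilde Q(\tau,\gamma_{t,x,z}(\tau))\,d\tau.$$
The bounds on $\phi$ are immediate. By Gronwall's inequality the integrals are Lipschitz in $(t,x)$, uniformly in $z$. So $\phi$ is Lipschitz.

Let $\gamma$ be the forward trajectory from $(t,x)$ with a constant control $e$, $|e|\le1$. Concatenating controls gives
$$\phi(t',\gamma(t'))\ge\phi(t,x)+\int_t^{t'}\tilde Q(\tau,\gamma(\tau))\,d\tau\qquad(t'>t).$$
Wherever $\phi$ is differentiable, it follows that $\partial_t\phi+b\,e\cdot\nabla\phi\ge Q$. Minimise over $e$. ∎

Put $A_0=A$ and, for $0<\varepsilon\le1/2$,
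$$A_\varepsilon=\sigma^TM_h\sigma+\varepsilon^2\,\mathrm{Id}.$$
Here $h=\varepsilon^{2/\alpha}$ for Theorems 2(a) and 3, and $h=\varepsilon^{1/\alpha}$ for Theorem 2(b). These matrices satisfy Gevrey, respectively $C^\infty$, bounds in $x$ uniformly in $\varepsilon$.

**Lemma 8.** There are Lipschitz functions $\phi_\varepsilon\ge0$ such that, for $0\le\eta\le\varepsilon$, $\tau\in\mathbb R$ and $\xi\in\mathbb R^n$,
$$A_\eta\le CA_\varepsilon,\qquad |(A_\varepsilon-A_\eta)\xi|\le C\varepsilon A_\varepsilon[\xi]^{1/2}, \tag{12}$$
$$\partial_tA_\varepsilon[\xi]+2|\tau A_\eta\xi\cdot\nabla\phi_\varepsilon|\le\partial_t\phi_\varepsilon\,(\tau^2+A_\varepsilon[\xi])\quad\text{a.e.} \tag{13}$$
Moreover, $\Phi(\varepsilon)=\sup\phi_\varepsilon$ satisfies
$$\Phi(\varepsilon)=o(\varepsilon^{-1/(s-1)})\ \text{ in Theorem 2},\qquad \Phi(\varepsilon)\le C\log(1/\varepsilon)\ \text{ in Theorem 3}. \tag{14}$$

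*Proof.* The first inequality in (12) follows from (5) and (6).

In Theorems 2(a) and 3, we have $|A_\varepsilon-A_\eta|\le C\varepsilon^2$, which gives the second. By (6) and Cauchy–Schwarz for $A_\eta$, there is a constant $K$ such that
$$\partial_tA_\varepsilon[\xi]\le KQ_hA_\varepsilon[\xi],\qquad 2|\tau A_\eta\xi\cdot\xi'|\le K\sqrt{a+h^\alpha}\,|\xi'|\,(\tau^2+A_\varepsilon[\xi]).$$
Apply Lemma 7 with $b=K\sqrt{a+h^\alpha}$ and $Q=KQ_h$. This gives (13) and $\Phi(\varepsilon)\le T+K\mathcal Q(h)$. Proposition 4 now gives (14), since $2/\alpha\le1/(s-1)$ in Theorem 2(a).

In Theorem 2(b), we have $|\sigma\xi|^2\le CA_\varepsilon[\xi]$ and $|(A_\varepsilon-A_\eta)\xi|\le C\varepsilon|\sigma\xi|+\varepsilon^2|\xi|$. This gives (12). Since $|\partial_tM_h|\le Ch^{\alpha-1}$, we can take $\phi_\varepsilon=C\varepsilon^{-(1-\alpha)/\alpha}t$. Then (14) holds because $(1-\alpha)/\alpha<1/(s-1)$. ∎

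## 5. Energy estimates

For $\eta>0$, let $P_\eta$ be (4) with $A$ replaced by $A_\eta$. It is strictly hyperbolic, its coefficients are smooth in $x$, and $\partial_tA_\eta$ is bounded. By the classical energy theory, $P_\eta u_\eta=0$ with the data in $(*)$ has a solution $u_\eta\in C^2([0,T];H^\infty)$.

For small $\eta$ we have $A_\eta[\nabla\rho]\le1$ on $\Omega$. By finite propagation speed, $u_\eta$ then has the support stated in $(*)$. We need bounds that are uniform in $\eta$.

Let $0<\eta\le\varepsilon\le1/2$, and let $N\ge1$ be an integer. **Constants below are independent of $\eta$, $\varepsilon$ and $N$.** Put $\iota=1$ if $\eta<\varepsilon$, and $\iota=0$ if $\eta=\varepsilon$. With $\phi=\phi_\varepsilon$, define
$$\|v\|_\phi^2=\int e^{-\phi}|v|^2dx,\qquad \mathcal E(v)^2=\int e^{-\phi}\big(v_t^2+A_\varepsilon[\nabla v]+N^2v^2\big)dx.$$
Write $\Box v=v_{tt}-\operatorname{div}(A_\eta\nabla v)$. One integration by parts gives, for a.e. $t$,
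$$\begin{aligned}\frac d{dt}\mathcal E(v)^2=\int e^{-\phi}\Big\{&-\phi_t\big(v_t^2+A_\varepsilon[\nabla v]+N^2v^2\big)+(\partial_tA_\varepsilon)[\nabla v]+2v_tA_\eta\nabla v\cdot\nabla\phi\\&+2(A_\varepsilon-A_\eta)\nabla v\cdot\nabla v_t+2v_t\Box v+2N^2vv_t\Big\}dx.\end{aligned}$$
The first line is nonpositive by (13), which also implies $\phi_t\ge0$. By (12),
$$\frac d{dt}\mathcal E(v)^2\le2\mathcal E(v)\big(N\mathcal E(v)+C\iota\varepsilon\|\nabla v_t\|_\phi+\|\Box v\|_\phi\big).$$

Let $P_\eta u=f$ with $u\in C^2([0,T];H^\infty)$ real, and put $E_k=\max_{|\beta|=k}\mathcal E(\partial_x^\beta u)$. We obtain
$$E_k(t)\le E_k(0)+\int_0^t\Big(NE_k+C\iota\varepsilon E_{k+1}+\max_{|\beta|=k}\|\Box\partial^\beta u\|_\phi\Big)d\tau. \tag{15}$$
The unweighted norms
$$U_k=\sup_t\max_{|\beta|=k}\big(\|\partial^\beta u\|_{H^1}+\|\partial^\beta u_t\|_{L^2}\big)$$
satisfy
$$C^{-1}\varepsilon e^{-\Phi(\varepsilon)/2}U_k\le\sup_tE_k\le CNU_k. \tag{16}$$

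In the Gevrey case, fix $R\ge1$ such that $R^{i+1}i!^s$ bounds all $x$-derivatives of order $i$ of the following: the entries of $A_\eta$, $\nabla A_\eta$, $\sigma^Tg$ and $c$, in $L^\infty$; and the data, in $H^1$. Constants may depend on $R$.

**Lemma 9.** For $|\beta|=k$,
$$\|\Box\partial^\beta u\|_\phi\le\|\partial^\beta f\|_{L^2}+C_k\max_{j\le k}E_j. \tag{17}$$
In the Gevrey case, if $f=0$ and $k\le2N$, then, with $C$ independent of $k$,
$$\|\Box\partial^\beta u\|_\phi\le CN\sum_{j=0}^k\big(R(2N)^s\big)^jE_{k-j}. \tag{18}$$

*Proof.* Differentiate the equation by Leibniz's rule. The only terms of $\Box\partial^\beta u-\partial^\beta f$ with more than $k$ derivatives on $u$ are
$$-g\cdot\sigma\nabla\partial^\beta u\qquad\text{and}\qquad\sum_l\beta_l\operatorname{tr}\big(\partial_lA_\eta\,\nabla^2\partial^{\beta-e_l}u\big).$$
The first has weighted norm at most $CE_k$, by (5) and (12).

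For the second we recall Oleinik's inequality. Let $H$ be a symmetric matrix with eigenvalues $\lambda_i$ and orthonormal eigenvectors $z_i$. Glaeser's inequality for the functions $x\mapsto A_\eta[z_i]$ gives
$$|\operatorname{tr}(\partial_lA_\eta\,H)|^2\le C\sum_i\lambda_i^2A_\eta[z_i]=C\operatorname{tr}(HA_\eta H).$$
For $H=\nabla^2w$, the last trace equals $\sum_iA_\eta[\nabla\partial_iw]$. By (12), the second term therefore has weighted norm at most $CkE_k$.

Every remaining term contains a derivative of $u$ of order $k-j$, with $0\le j\le k$. That derivative has weighted norm at most $E_{k-j}/N$. This proves (17).

In such a term, $i\in\{j,j+1,j+2\}$ derivatives fall on one of the coefficients listed above, and $i\le k$. The multi-index binomial coefficients of order $i$ sum to $\binom ki$. For $k\le2N$ we have $i!\le2(2N)^j$, so
$$\binom kiR^{i+1}i!^s\le R^{i+1}(2N)^i\,i!^{s-1}\le CN^2\big(R(2N)^s\big)^j.$$
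This proves (18). ∎

## 6. Proofs of Theorems 2 and 3

### 6.1 Theorem 2

Take $u=u_\eta$. Let $\delta\in(0,1)$, to be fixed below, and put
$$L=L_N=2R(2N)^s,\qquad \varepsilon_N=\delta^2N/L_N,\qquad \varepsilon=\max(\eta,\varepsilon_N).$$
Here $\varepsilon_N$ is a constant multiple of $N^{1-s}$. By (14), there are $N_0$ and $\eta_0$, depending on $\delta$, such that
$$\Phi(\varepsilon)\le N,\qquad 2^{-N}\le\varepsilon\le1/2\qquad(N\ge N_0,\ \eta\le\eta_0). \tag{19}$$

Define
$$\theta_k=L^{-k}\delta^{2\max(k-N,0)},\qquad F(t)=\max_{0\le k<2N}\theta_kE_k(t).$$
We have three bounds, with constants independent of $\delta$.

* The bounds on the data give $F(0)\le CN$.
* Since $\theta_k\le L^{-j}\theta_{k-j}$, (18) gives $\theta_k\|\Box\partial^\beta u\|_\phi\le CN\sum_j2^{-j}F\le CNF$ for $|\beta|=k<2N$.
* We have $\theta_k\le L\delta^{-2}\theta_{k+1}$, and $\varepsilon=\varepsilon_N$ whenever $\iota=1$. Hence $\iota\varepsilon\theta_kE_{k+1}\le\iota N\theta_{k+1}E_{k+1}$.

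So (15) gives
$$F(t)\le CN+CN\int_0^t\big(F+\iota\,\theta_{2N}E_{2N}\big)d\tau.$$
Apply Gronwall's inequality, keep the term $k=N$ on the left, and use (16) and (19). We obtain
$$L_N^{-N}U_N\le C_0^N\big(1+\iota\,\delta^{2N}L_N^{-2N}U_{2N}\big),$$
where $C_0\ge1$ is independent of $\delta$, $\eta$ and $N$.

Put $Y_N=(\delta/L_N)^NU_N$. Since $L_{2N}=2^sL_N$,
$$Y_N\le(4^sC_0\delta)^N(1+\iota Y_{2N}).$$
Now fix $\delta=(2\cdot4^sC_0)^{-1}$. Then
$$Y_N\le\tfrac12+\tfrac12\,\iota\,Y_{2N}\qquad(N\ge N_0,\ \eta\le\eta_0).$$

For fixed $\eta$ and all sufficiently large $N$, we have $\varepsilon_N\le\eta$, and so $\iota=0$. Downward induction along $N,2N,4N,\dots$ gives $Y_N\le1$ for every $N\ge N_0$. That is,
$$U_N\le(2^{s+1}R/\delta)^NN^{sN}\qquad(N\ge N_0),$$
uniformly in $\eta\le\eta_0$. The lower derivatives are bounded by Poincaré's inequality, because the supports lie in a fixed compact set.

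Thus $u_\eta$ and $\partial_tu_\eta$ satisfy uniform $G^s$ bounds. By the equation, so does $\partial_t^2u_\eta$. By Arzelà–Ascoli, along a sequence $\eta\to0$ the functions $u_\eta$ and $\partial_tu_\eta$ converge uniformly with all their $x$-derivatives. Since $A_\eta\to A$ uniformly, the limit solves $Pu=0$ with the given data. It has the same Gevrey bounds and support, and the equation shows that it lies in $C^2([0,T];G^s)$. This proves $(*)$, and hence Theorem 2. ∎

### 6.2 Theorem 3

Take $N=1$. By (14), there is an integer $\nu\ge1$ with $\varepsilon^{-1}e^{\Phi(\varepsilon)/2}\le\varepsilon^{-\nu}$. For a solution of $P_\eta u=f$, put
$$D_k=\|u(0)\|_{H^{k+1}}+\|u_t(0)\|_{H^k}+\sup_t\|f\|_{H^k},$$
and let $\bar U_k=\max_{j\le k}U_j$ and $\bar E_k=\sup_t\max_{j\le k}E_j$. From (15), (17) and Gronwall's inequality,
$$\bar E_k\le C_k(D_k+\iota\varepsilon\bar E_{k+1}).$$

Taking $\varepsilon=\eta$ and using (16) gives $\bar U_k\le C_k\eta^{-\nu}D_k$ for every $k$. For general $\varepsilon\ge\eta$, iterating $p$ times gives
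$$\bar U_k\le C_{k,p}\,\varepsilon^{-\nu}\big(D_{k+p}+\varepsilon^p\bar U_{k+p}\big)\le C_{k,p}\,\varepsilon^{-\nu}(1+\varepsilon^p\eta^{-\nu})D_{k+p}.$$
For small $\eta$, choose $\varepsilon=\eta^{1/(2\nu)}$ and $p=2\nu^2$. Then
$$\bar U_k\le C_k\,\eta^{-1/2}D_{k+p}. \tag{20}$$

The difference $w=u_\eta-u_{\eta/2}$ has zero data and satisfies
$$P_\eta w=(P_{\eta/2}-P_\eta)u_{\eta/2}.$$
The operator on the right is $\eta^2$ times a fixed second order operator. Apply (20) first to $u_{\eta/2}$ and then to $w$. This gives
$$\bar U_k(w)\le C_k\,\eta\,\big(\|u_0\|_{H^{k+2p+2}}+\|u_1\|_{H^{k+2p+1}}\big).$$
Hence $u_{2^{-j}}$ converges in $C^1([0,T];H^k)$ for every $k$. The limit solves $Pu=0$ and has the required support. By the equation it is smooth in $t$ as well. This proves $(*)$, and hence Theorem 3. ∎

## 7. Rockland operators and sharpness

**Proof of Theorem 1.** Let $a_h$ be the regularisation of $a(t)$ defined in §3. Apply Proposition 4(1) to $M=a(t)\chi(x)^2$, where $\chi$ is a cutoff with $\chi(0)=1$, and to the constant curve $\gamma=0$. With (6), this gives
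$$\int_0^T\frac{|a_h'|}{a_h}\,dt=o(1/h).$$

Let $\Gamma(t,\lambda)$ be the fundamental matrix of $v''+\lambda^2a(t)v=0$, acting on $(v,v')$. The energy $e=|v'|^2+\lambda^2a_h|v|^2$ satisfies
$$e'=\lambda^2a_h'|v|^2+2\lambda^2(a_h-a)\operatorname{Re}(v\bar v')\le\Big(\frac{|a_h'|}{a_h}+C\lambda h^{\alpha/2}\Big)e.$$
Fix $\vartheta>0$ and take $h=\vartheta\lambda^{-1/s_\alpha}$. Then $\lambda h^{\alpha/2}=\vartheta^{\alpha/2}\lambda^{1/s_\alpha}$, and $1\le\lambda^2a_h\le C\lambda^2$ for large $\lambda$. Therefore
$$\limsup_{\lambda\to\infty}\lambda^{-1/s_\alpha}\log\sup_t|\Gamma(t,\lambda)|\le CT\vartheta^{\alpha/2}.$$
Since $\vartheta$ is arbitrary, for every $\delta>0$ and $1\le s\le s_\alpha$ we have
$$\sup_t|\Gamma(t,\lambda)|\le C_\delta\,e^{\delta\lambda^{1/s}}\qquad(\lambda\ge0).$$

Define $(u,u_t)=\Gamma(t,\mathcal R^{1/2})(u_0,u_1)$ by the spectral theorem. Taking $\delta<B-B'$ gives the stated estimate, and dominated convergence gives the regularity in time. For uniqueness, apply the spectral projections $\mathbf 1_{[0,k]}(\mathcal R)$. They reduce (1) to an ordinary differential equation with a bounded operator coefficient. ∎

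**Sharpness.** By [CJS, Theorem 3], there is $0\le a\in\Lambda^\alpha$ for which the Cauchy problem for $u_{tt}=a(t)u_{xx}$ is not well posed in $G^s(\mathbb R)$ for any $s>s_\alpha$. Fix this $a$ and some $s>s_\alpha$.

*Theorem 1 fails at this $s$ for every $\mathcal R$.* The spectrum of $\mathcal R$ is closed, invariant under dilations and different from $\{0\}$. It therefore equals $[0,\infty)$. Suppose that (1) were solvable for all data in the domain of $e^{\mathcal R^{1/(2s)}}$. The closed graph theorem would then give $\sup_t|\Gamma(t,\lambda)|\le Ce^{\lambda^{1/s}}$ for all $\lambda\ge0$. By the Fourier transform and finite propagation speed, the problem on $\mathbb R$ would be well posed in $G^{s'}$ for $s_\alpha<s'<s$. This is a contradiction.

*Theorem 2(a) fails at this $s$ on every stratified group.* Let $X_1,\dots,X_q$ be a basis of the first layer. The first exponential coordinate $x_1$ is a homomorphism to $\mathbb R$, and $X_jx_1=\delta_{j1}$. Take data depending only on $x_1$. By uniqueness in $C^2$ and left invariance, any solution of $u_{tt}+a(t)\mathcal Lu=0$ with these data depends only on $(t,x_1)$. It therefore solves the one-dimensional problem, and the counterexample applies.
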